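\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Sp{{\mathbb S}^2}
\newcommand\cB{\mathcal B}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\fm{\mathfrak m}
\newcommand\Id{\mathrm{Id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\brak}[1]{\langle #1 \rangle}

\begin{document}

\title{Finite-time breakdown of the Lenard--Balescu equation\\ with Coulomb interaction in $\R^3$}
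\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spatially homogeneous Lenard--Balescu equation with Coulomb interaction, far from thermal equilibrium. Its collision kernel is built from the resolvent of the linearized Vlasov--Poisson equation, and it presupposes that the velocity distribution is linearly stable. We prove that the evolution does not preserve this property. For every value of the usual cutoff at large wavenumbers, we construct smooth, positive, Penrose-stable data whose unique classical solution reaches the threshold of a long-wave instability in finite time. The data are axisymmetric, and every axisymmetric continuation with a locally integrable diffusion matrix ends shortly afterwards. Thus global existence for large data, which holds for the Landau equation, fails once dynamical screening is included. The proof separates the contribution of the weakly damped poles of the resolvent from a regular remainder, and gives estimates that are uniform up to the threshold.
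\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}
\subsection{The problem at hand}

The collisional relaxation of a spatially homogeneous plasma is described by the equation of Lenard \cite{Lenard} and Balescu \cite{Balescu},
\begin{equation}\label{eq:LB}
\left\{
\begin{array}{l}
\displaystyle \partial_tF=\nabla\cdot\int_{\R^3}\mathbf B_F(v,v-v')\big(F(v')\nabla F(v)-F(v)\nabla F(v')\big)\,dv',\\[3mm]
\displaystyle \mathbf B_F(v,w)=\int_{|k|\le\kappa}\frac{k\otimes k}{|k|^4}\,\frac{\delta(k\cdot w)}{|\epsilon_F(k,k\cdot v)|^2}\,dk,\\[4mm]
\displaystyle \epsilon_F(k,k\cdot v)=1+\frac1{|k|^2}\int_{\R^3}\frac{k\cdot\nabla F(v')}{k\cdot(v-v')+i0}\,dv',\\[4mm]
F(0,v)=F_{in}(v).
\end{array}\right.
\end{equation}
Here $F(t,v)\ge0$ is the velocity distribution and the physical constants are set to one. The cutoff $\kappa\in(0,\infty)$ is part of the model and removes collisions that are not grazing. There is no cutoff at long waves, which are screened by the dielectric function $\epsilon_F$.

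For $(\omega,u)\in\Sp\times\R$, define the Radon transform and the \emph{dispersion function} of $F$ by
\begin{equation}\label{eq:Psi}
R_F(\omega,u)=\int_{\omega\cdot v=u}F,\qquad
\Psi_F(\omega,u)=\int_\R\frac{\partial_yR_F(\omega,y)}{u-y+i0}\,dy=\int_0^\infty te^{iut}\widehat F(t\omega)\,dt .
\end{equation}
We write $\Psi_F=X_F+iY_F$, so that $Y_F=-\pi\partial_uR_F$. For $k=r\omega$ we have $\epsilon_F=1+r^{-2}\Psi_F(\omega,\omega\cdot v)$. Set
\[
J(\Psi)=\int_0^\kappa\frac{r^3\,dr}{|r^2+\Psi|^2},\qquad \cR^*g(v)=\int_{\Sp}g(\omega,\omega\cdot v)\,d\omega .
\]
In polar coordinates for $k$, equation \eqref{eq:LB} becomes
\begin{equation}\label{eq:AB}
\partial_tF=\nabla\cdot(A_F\nabla F-B_FF),\quad
A_F=\cR^*\big[\omega\otimes\omega\,J(\Psi_F)R_F\big],\quad
B_F=\cR^*\big[\omega\,J(\Psi_F)\partial_uR_F\big].
\end{equation}
We call $F$ \emph{stable} if it satisfies the condition of Penrose \cite{Penrose},
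\begin{equation}\label{eq:Penrose}
\Psi_F(\omega,u)\notin(-\infty,0]\qquad\text{for all }(\omega,u)\in\Sp\times\R .
\end{equation}
The Vlasov--Poisson equation linearized at $F$ then has no growing mode. Linear stability is assumed in the derivation of \eqref{eq:LB}, and $J$ is infinite on $[-\kappa^2,0]$. Since $F$ evolves, one has to ask whether the equation propagates its own hypothesis: do smooth stable data give rise to global solutions?

If $\epsilon_F$ is replaced by $1$ and small wavenumbers are cut off, \eqref{eq:LB} is the Landau--Coulomb equation. Guillen and Silvestre \cite{GS} proved that its smooth, rapidly decaying solutions are global. Much less is known with dynamical screening. Strain \cite{Strain} treated the linearization of \eqref{eq:LB} at the Maxwellian. He computed $J$ and showed that the Coulomb kernel grows exponentially in velocity there. Duerinckx and Winter \cite{DW} replaced the Coulomb potential by a smooth one, and proved global well-posedness near the Maxwellian and local well-posedness for large data with nondegenerate $\epsilon_F$. Jung and Nguyen \cite{JN} extended the result near the Maxwellian to a periodic box. The question of going beyond local existence is raised in \cite[after Theorem 3]{DW}, where a possible degeneration of $\epsilon_F$ is named as an obstacle.

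Physicists have observed, in simulations of other long-range systems, that slow collisional relaxation can carry a state to a Vlasov instability; see e.g.\ \cite{CCGM}. It is also classical that \eqref{eq:LB} has to be modified for unstable plasmas \cite{RO}. This does not decide what solutions of \eqref{eq:LB} do. The kernel diverges as the threshold is approached, and the enhanced collisions might keep the solution stable.

We show that they do not. Our starting point is the spectral surgery of Bedrossian, Masmoudi and Mouhot \cite{BMM} (see also \cite{HKNR}). They split the Vlasov--Poisson resolvent $1/\epsilon_F$ into the contribution of its weakly damped poles and a regular remainder. We make the same splitting in the variable $|k|$, at fixed phase velocity $u$. For $X<0$ and $|Y|\le|X|\ll1$ it reads
\[
J(X+iY)=\frac{\pi|X|}{2|Y|}+O\big(\log(1/|X|)\big).
\]
At large $|u|$ the pole is the Langmuir wave. Its small damping rate $|Y|$ is compensated by the factor $R_F$ in \eqref{eq:AB}, and for algebraic tails it produces a diffusion $A_F\gtrsim\brak v^{-1}$ in all directions. This lets us solve the equation at large velocities. At bounded $u$, we let a new pole emerge from $k=0$. Its weight $|X|$ vanishes as it appears, so $J$ is only logarithmically singular up to the threshold. We prove that such a singularity is too weak to stop the crossing.

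\subsection{Main results}

Fix $\kappa>0$ and $K\ge6$, and let $F^\flat=c_K\brak v^{-K}$ have mass one. A function is \emph{axisymmetric} if it is invariant under rotations about the $v_3$ axis. We use the weighted spaces
\[
\cY=H^{31/20}_{K}\cap H^{21/10}_{K-1},\qquad \cX=H^{12/5}_K\cap C^{21/20}_K\subset\cY ,
\]
defined in Subsection \ref{sec:notation}. The lower index is the rate of decay, and both spaces contain $F^\flat+\mathcal S(\R^3)$. The precise regularity exponents have no special meaning.

\begin{definition}
A \emph{solution} on $[0,T]$ is a positive $F\in C([0,T];\cY)$ such that $A_F$, $A_F\nabla F$ and $B_FF$ are locally integrable on $[0,T]\times\R^3$ and \eqref{eq:AB} holds in distributions. Stability is not required.
\end{definition}

\begin{theorem}\label{thm:main}
There are a stable, positive, axisymmetric probability density $F_{in}\in F^\flat+\mathcal S(\R^3)$ and times $0<T_*<T_1<\infty$ with the following properties.
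\begin{itemize}
\item \textbf{Existence and uniqueness.} There is a solution $F$ on $[0,T_*]$ with data $F_{in}$. For $t<T_*$ it is stable and classical, that is, $C^1$ in $t$ and $C^2$ in $v$. Every solution with these data, axisymmetric or not, agrees with $F$ as long as both are defined.
\item \textbf{Loss of stability.} The function $\Psi_{F(T_*)}$ has a zero, and
\[
\sup_{\omega\in\Sp,\ |u|\le1}J\big(\Psi_{F(t)}(\omega,u)\big)\longrightarrow\infty\qquad\text{as }t\uparrow T_* .
\]
\item \textbf{No continuation.} There is no axisymmetric solution on $[0,T_1]$ with data $F_{in}$.
\end{itemize}
\end{theorem}

The breakdown occurs near every marginally stable state of the following kind. For axisymmetric $F$, we regard $R_F$ and $\Psi_F$ as functions of $(z,u)$, where $z=\omega_3$. Since $\Psi_F(-\omega,-u)=\overline{\Psi_F(\omega,u)}$, it suffices to consider $z\ge0$.

\begin{definition}\label{def:thr}
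A \emph{threshold state} is an axisymmetric $F_*\ge F^\flat/2$ such that $F_*-F^\flat$ is a Schwartz function with Fourier transform vanishing near the origin, and such that, for some closed rectangle $\cU=I\times I'\subset(0,1)^2$:
\begin{itemize}
\item[(a)] $\Psi_{F_*}$ takes no value in $(-\infty,0)$. It has zeros, and those with $z\ge0$ lie in the interior of $\cU$.
\item[(b)] $\partial_uY_{F_*}<0$ on $\cU$, and for each $z\in I$ the function $Y_{F_*}(z,\cdot)$ vanishes at an interior point $u_*(z)$ of $I'$.
\item[(c)] $u_*(z)-zu_*'(z)>0$ on $I$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:thr}
Threshold states exist. Given any threshold state $F_*$, the data in Theorem \ref{thm:main} can be chosen with $\norm{F_{in}-F_*}_{\cX}+T_1$ arbitrarily small.
\end{theorem}

\begin{remark}
Condition (b) says that the marginal $R_{F_*}(z,\cdot)$ has a nondegenerate local minimum, as in the two-stream instability. Condition (c) says that the envelope of the resonant planes $\omega\cdot v=u_*(\omega_3)$ avoids the axis of symmetry.
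\end{remark}

\begin{remark}
There is no concentration of particles. Up to time $T_*$ the solution is bounded in $C^1$ and comparable to $\brak v^{-K}$. We do not determine whether higher derivatives blow up.
\end{remark}

\begin{remark}
The first two statements of Theorem \ref{thm:main} exclude a global stable solution without any symmetry assumption. The third allows the solution to touch the threshold or slide along it, and it is proved for axisymmetric continuations only. We do not treat Gaussian tails or smooth potentials.
\end{remark}

\subsection{Notation}\label{sec:notation}

We write $\brak x=(1+|x|^2)^{1/2}$ and $\widehat f(\xi)=\int e^{-i\xi\cdot v}f\,dv$. Implicit constants may depend on $\kappa$, $K$ and $F_*$.

Fix a smooth radial cutoff $\chi_0$, equal to $1$ on $|x|\le1$ and supported in $|x|\le2$. For $j\ge1$ put $\chi_j(x)=\chi_0(x)-\chi_0(2x)$, so that $\sum_{j\ge0}\chi_j(2^{-j}v)=1$. Let $0\le\tilde\chi_j\le1$ be a smooth radial cutoff equal to $1$ near the support of $\chi_j$ and supported in $|x|\le4$. For $j\ge1$ we take it independent of $j$ and supported in $|x|\ge1/4$. For $E=H^s$ or $C^s$, define
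\[
\norm f_{E_\gamma}=\sup_{j\ge0}2^{\gamma j}\norm{\chi_jf(2^j\cdot)}_E .
\]
On the cylinder $\Sp\times\R$ we use the same notation, cutting off and dilating in $u$ only. Norms on the cylinder involve derivatives in both $\omega$ and $u$.

The rotation fields $\Omega_{lm}=x_l\partial_m-x_m\partial_l$ act on the cylinder through $\omega$. We denote by $\Delta_q$, $q\ge0$, the inhomogeneous Littlewood--Paley blocks on $\R^3$, and set
\[
\norm f_{\cB^s_p}=\sup_q2^{qs}\norm{\Delta_qf}_{L^p},\qquad \norm f_{\cB^1_{2,1}}=\sum_q2^q\norm{\Delta_qf}_{L^2}.
\]
We use the standard embeddings and product rules for these spaces \cite[Chapter 2]{BCD}, in particular
\begin{equation}\label{eq:prod}
\norm{fg}_{\cB^s_2}\lesssim\norm f_{L^\infty}\norm g_{\cB^s_2}+\norm f_{\cB^s_2}\norm g_{L^\infty}\ \ (s>0),\qquad
\norm{fg}_{\cB^s_p}\lesssim\norm f_{C^\theta}\norm g_{\cB^s_p}\ \ (0<s<\theta).
\end{equation}

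\section{Decomposition of the collision kernel}

\subsection{The Radon transform and its adjoint}

The smoothing of the Radon transform is classical \cite{Natterer}, and it was used for the Lenard--Balescu equation in \cite{DW}. We need versions that keep track of the scale.

\begin{lemma}\label{lem:Radon}
For $s\ge0$ and $\gamma>3$,
\begin{equation}\label{eq:Radon}
\norm{R_f}_{H^{s+1}_{\gamma-2}}+\norm{Y_f}_{H^s_{\gamma-1}}+\norm{X_f}_{H^s_2}\lesssim\norm f_{H^s_\gamma}.
\end{equation}
If $f$ is axisymmetric and $I\subset(-1,1)$ is a compact interval, then
\begin{equation}\label{eq:Radonsup}
\sup_{I\times\R}|\Psi_f|\lesssim\sum_{j\ge0}2^j\norm{\chi_jf(2^j\cdot)}_{\cB^1_{2,1}} .
\end{equation}
\end{lemma}

\begin{proof}
The Fourier transform of $R_g(\omega,\cdot)$ is $t\mapsto\widehat g(t\omega)$. Hence, by Plancherel,
\begin{equation}\label{eq:Planch}
\norm{\partial_uR_g}_{L^2(\Sp\times\R)}=c\norm g_{L^2(\R^3)} .
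\end{equation}
Moreover $\partial_uR_g=\sum_l\omega_lR_{\partial_lg}$ and $\Omega_{lm}R_g=R_{\Omega_{lm}g}=\partial_u(\omega_mR_{x_lg}-\omega_lR_{x_mg})$. If $g$ is supported in a fixed ball, these identities and the boundedness of the Hilbert transform give
\begin{equation}\label{eq:Radonloc}
\norm{R_g}_{H^{s+1}}+\norm{\Psi_g}_{H^s}\lesssim\norm g_{H^s}
\end{equation}
for integer $s$, and then for all $s\ge0$ by interpolation.

With $g_j=\chi_jf(2^j\cdot)$ we have
\[
R_f=\sum_j2^{2j}R_{g_j}(\omega,2^{-j}u),\qquad \Psi_f=\sum_j2^{j}\Psi_{g_j}(\omega,2^{-j}u).
\]
Consider the $i$-th shell in $u$. For $j\ge i-3$, the dilation $u\mapsto2^{i-j}u$ costs at most $C2^{(j-i)/2}$ in any Sobolev norm. These terms therefore add up to $O(2^{(2-\gamma)i})\norm f_{H^s_\gamma}$ for $R_f$ and $O(2^{(1-\gamma)i})\norm f_{H^s_\gamma}$ for $\Psi_f$. The terms with $j<i-3$ contribute only to $X_f$. Since $X_{g_j}=-\int R_{g_j}(\omega,y)(u-y)^{-2}dy$ for $|u|>2$, each is $O(2^{(1-\gamma)j}2^{-2(i-j)})\norm f_{H^s_\gamma}$. Summing proves \eqref{eq:Radon}.

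By real interpolation of \eqref{eq:Radonloc}, the map $g_j\mapsto\Psi_{g_j}$ is also bounded on $\cB^1_{2,1}$. For axisymmetric $g_j$ and $z\in I$, the image is a function of two variables. The embedding $\cB^1_{2,1}(\R^2)\subset L^\infty$ gives \eqref{eq:Radonsup}.
\end{proof}

\begin{lemma}\label{lem:back}
Let $j\ge0$ and $r\ge1/8$, with $r\le1$ if $j=0$. For $g$ supported in $|u|\le2$, put $\cT_rg(x)=\tilde\chi_j(x)\,r\,\cR^*g(rx)$. Then, for $0\le m\le1$,
\begin{equation}\label{eq:back}
\norm{\cT_rg}_{L^2}\lesssim\norm g_{L^2},\qquad
\norm{\cT_rg}_{H^{1+m}}\lesssim r^{1/2}\norm g_{H^m},\qquad
\norm{\cT_rg}_{H^{1+m}}\lesssim r^{m/2}\norm g_{H^1}.
\end{equation}
Next let $0<\theta<1$, and let $\mu\ge|g|$ be a function on the cylinder such that
\begin{equation}\label{eq:maj}
|g(P)-g(P')|\le|P-P'|^\theta\big(\mu(P)+\mu(P')\big),\qquad \cR^*\mu\le N\brak v^{-1}.
\end{equation}
Then $\norm{\cT_rg}_{C^\theta}\lesssim N$. In particular $\norm{\cT_rg}_{C^\theta}\lesssim\norm g_{C^\theta}$.
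\end{lemma}

\begin{proof}
For $x$ in the support of $\tilde\chi_j$, the set $\{\omega:|\omega\cdot rx|\le2\}$ has measure $O(1/r)$. So $|\cT_rg(x)|^2\lesssim r\int|g(\omega,r\omega\cdot x)|^2d\omega$, and integration over $|x|\le4$ gives the first bound. The dual of \eqref{eq:Planch} is $\norm{\nabla\cR^*g}_{L^2}\lesssim\norm g_{L^2}$, which after scaling gives the second bound for $m=0$.

We have $\Omega_{lm}\cR^*g=\cR^*\Omega_{lm}g$ and $v\cdot\nabla\cR^*g=\cR^*(u\partial_ug)$, and these fields span the tangent space on an annulus. For $j=0$ we use $\nabla\cR^*g=\cR^*(\omega\partial_ug)$ instead. Applying the two bounds just proved to derivatives of $g$, we get $\norm{\cT_rg}_{H^1}\lesssim\norm g_{H^1}$ and $\norm{\cT_rg}_{H^2}\lesssim r^{1/2}\norm g_{H^1}$. Interpolation gives \eqref{eq:back}.

For nearby points $x,x'$ of the annulus, write $x'=\rho Ox$ with a rotation $O$ and $|\rho-1|+|O-\Id|\lesssim|x-x'|$. Then $\cR^*g(rx')=\int g(O\omega,\rho r\omega\cdot x)\,d\omega$, and \eqref{eq:maj} yields
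\[
|\cR^*g(rx)-\cR^*g(rx')|\lesssim|x-x'|^\theta\big(\cR^*\mu(rx)+\cR^*\mu(rx')\big).
\]
For $j=0$ this inequality is immediate. It proves the H\"older bound. The last claim is the case $\mu=\norm g_{C^\theta}\mathbf 1_{|u|\le2}$.
\end{proof}

\subsection{Extraction of the poles}

Part (i) of the next lemma rearranges the explicit formula for $J$ in \cite{Strain}.

\begin{lemma}[Pole and remainder]\label{lem:pole}
\begin{itemize}
\item[(i)] If $-\kappa^2/2\le X<0$ and $0<|Y|\le|X|$, then
\[
J(X+iY)=\frac{\pi|X|}{2|Y|}+J_{reg},\qquad |J_{reg}|\lesssim\log(2+|X|^{-1}),\qquad|\nabla J_{reg}|\lesssim|X|^{-1}.
\]
\item[(ii)] For each $C_0$, in the region $X\ge-C_0|Y|$, $0<|\Psi|\le C_0$, we have
\[
1\lesssim J(\Psi)\lesssim\log(2+|\Psi|^{-1}),\qquad|\nabla J(\Psi)|\lesssim|\Psi|^{-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The substitution $s=r^2+X$ gives
\[
J=\frac12\log\frac{|\kappa^2+\Psi|}{|\Psi|}-\frac X2\int_X^{\kappa^2+X}\frac{ds}{s^2+Y^2}.
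\]
In case (i) the interval of integration passes between the poles $s=\pm iY$. The integral over $\R$ is the residue contribution $\pi/|Y|$, which leaves
\[
J_{reg}=\frac12\log\frac{|\kappa^2+\Psi|}{|\Psi|}-\frac{|X|}2\Big(\int_{|X|}^\infty+\int_{\kappa^2+X}^\infty\Big)\frac{ds}{s^2+Y^2}.
\]
The term containing the first integral is smooth and homogeneous of degree $0$ on $|Y|\le|X|$. The term containing the second is bounded together with its gradient. This proves (i). In case (ii) we have $|r^2+\Psi|\approx r^2+|\Psi|$, and the bounds follow from the definition of $J$.
\end{proof}

\subsection{The dispersion function near a threshold state}

Fix a threshold state $F_*$; one is constructed in Subsection \ref{sec:thr}. We identify $\cU$ with the corresponding subset of the cylinder, and write $-\cU$ for its image under $(\omega,u)\mapsto(-\omega,-u)$. A direct computation gives
\begin{equation}\label{eq:flat}
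R_{F^\flat}=\frac{2\pi c_K}{K-2}\brak u^{2-K},\quad Y_{F^\flat}=2\pi^2c_Ku\brak u^{-K},\quad X_{F^\flat}(0)>0,\quad X_{F^\flat}=-u^{-2}+O(|u|^{-3}).
\end{equation}
By \eqref{eq:Psi}, the difference $\Psi_{F_*}-\Psi_{F^\flat}$ is rapidly decreasing in $u$, uniformly in $\omega$.

\begin{lemma}\label{lem:geom}
There are $\delta>0$, $u_1\ge2$ and a compact subset $\cU'$ of the interior of $\cU$ such that the following hold uniformly for $\norm{F-F_*}_\cY\le\delta$.
\begin{itemize}
\item[(i)] $F\approx\brak v^{-K}$ and $R_F\approx\brak u^{2-K}$. For $|u|\ge u_1$,
\[
-X_F\approx u^{-2},\qquad Y_F\operatorname{sgn}u\approx|u|^{1-K},\qquad|Y_F|\le|X_F|\le\kappa^2/2 .
\]
\item[(ii)] On $\{|u|\le u_1\}\setminus(\pm\cU')$, the function $\Psi_F$ takes values in a fixed compact subset of $\C\setminus(-\infty,0]$.
\item[(iii)] If $F$ is axisymmetric, then $\Psi_F$ is bounded in $C^1(\cU)$ and $-\partial_uY_F\approx1$ on $\cU$. The zeros of $Y_F$ in $\cU$ form the graph of a function $u_F$, which is bounded in $C^1(I)$ and satisfies $u_F-zu_F'\gtrsim1$.
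\item[(iv)] For axisymmetric $F$, define the \emph{stability margin} $\fm(F)=\min_{z\in I}X_F(z,u_F(z))$. Then $\fm(F)\ge-\kappa^2/4$, and for any two such functions
\begin{equation}\label{eq:mLip}
|\fm(F)-\fm(F')|\lesssim\sup_\cU|\Psi_F-\Psi_{F'}| .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cU'$ be a compact neighborhood of the zeros of $\Psi_{F_*}$ in $\cU$. For $F=F_*$, statements (i)--(iii) follow from \eqref{eq:flat} and Definition \ref{def:thr}, and $\fm(F_*)=0$.

Put $f=F-F_*$. By \eqref{eq:Radon} and the embedding $H^{31/20}\subset C^{1/20}$ in three dimensions,
\[
\brak v^K|f|+\brak u^{K-2}|R_f|+\brak u^2|X_f|+\brak u^{K-1}|Y_f|\lesssim\delta .
\]
This gives (i) and (ii). If $f$ is axisymmetric, then $\Psi_f$ depends on two variables on $\cU$, which avoids the poles of $\Sp$. Since $H^{21/10}(\R^2)\subset C^1$, we get $\norm{\Psi_f}_{C^1(\cU)}\lesssim\delta$, and (iii) follows from the implicit function theorem. Finally $|u_F-u_{F'}|\lesssim\sup_\cU|Y_F-Y_{F'}|$, which gives (iv).
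\end{proof}

Let $F$ be axisymmetric with $\norm{F-F_*}_\cY\le\delta$. On $\cU$ we have $|Y_F|\approx|u-u_F(z)|$. We can therefore fix $C_0$, independent of $F$, such that $X_F\ge\fm(F)-C_0|Y_F|$ on $\cU$ and $X_F\ge-C_0|Y_F|$ on $\cU\setminus\cU'$. Define the \emph{truncated kernel}
\[
\tilde J_F=J\big(\max(X_F,-C_0|Y_F|)+iY_F\big)\ \text{ on }\pm\cU,\qquad\tilde J_F=J(\Psi_F)\ \text{ elsewhere}.
\]
Let $\tilde A_F,\tilde B_F$ be given by \eqref{eq:AB} with $\tilde J_F$ in place of $J(\Psi_F)$.

\begin{lemma}\label{lem:margin}
Such an $F$ is stable if and only if $\fm(F)>0$. If $\fm(F)\ge0$, then $(\tilde A_F,\tilde B_F)=(A_F,B_F)$. If $\fm(F)<0$, then $\int_{|v|\le2}\operatorname{tr}A_F\,dv=\infty$.
\end{lemma}

\begin{proof}
The first two claims follow from Lemma \ref{lem:geom} and the choice of $C_0$. If $\fm(F)<0$, Lemma \ref{lem:pole}(i) gives $J(\Psi_F)\ge c|u-u_F(z)|^{-1}$ for $z$ in some interval and $u$ near $u_F(z)$. Hence
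\[
\int_{|v|\le2}\operatorname{tr}A_F\,dv=\pi\iint(4-u^2)_+\,J(\Psi_F)R_F\,du\,d\omega=\infty .\qedhere
\]
\end{proof}

\subsection{Bounds on the coefficients up to the threshold}

For a symmetric matrix field $A$ and a vector field $B$ on $\R^3$, put
\[
A_j=2^j\tilde\chi_j\,A(2^j\cdot),\qquad B_j=2^{2j}\tilde\chi_j\,B(2^j\cdot).
\]
The constants in the next proposition do not depend on the stability margin.

\begin{proposition}\label{prop:coef}
Let $F$ be axisymmetric with $\norm{F-F_*}_\cY\le\delta$. Then $A=\tilde A_F$ and $B=\tilde B_F$ satisfy, for all $j\ge0$ and $0\le m\le9/20$,
\begin{equation}\label{eq:H}
\begin{gathered}
A\gtrsim\brak v^{-1}\Id,\qquad\norm{A_j}_{C^{1/20}}\lesssim1+j,\qquad\norm{B_j}_{C^{1/3}}\lesssim(1+j)2^j,\\
\norm{A_j}_{H^{1+m}}\lesssim2^{j/2},\qquad\norm{B_j}_{H^{1+m}}\lesssim2^{(1+m/2)j}.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $F$, except in $u_F$, and put $a=\tilde JR$ and $b=-\tilde JY/\pi$. Thus $A=\cR^*[\omega\otimes\omega\,a]$ and $B=\cR^*[\omega b]$. Lemmas \ref{lem:pole} and \ref{lem:geom} give $a\gtrsim\brak u^{-1}$, where for large $|u|$ the bound comes from the pole term $\pi|X|R/(2|Y|)$. Since $|\omega\cdot v|\le|v|$, the lower bound on $A$ follows.

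Let $\eta$ be a smooth cutoff, even under $(\omega,u)\mapsto(-\omega,-u)$, equal to $1$ near $\pm\cU'$ and supported in the interior of $\pm\cU$.

\smallskip\noindent\textbf{Step 1: away from the threshold.} Put
\[
a_i=2^i\chi_i(u)\,[(1-\eta)a](\omega,2^iu),\qquad b_i=2^{2i}\chi_i(u)\,[(1-\eta)b](\omega,2^iu).
\]
On the $i$-th shell, introduce the normalized quantities
\[
(R_i,X_i,Y_i)=\big(2^{(K-2)i}R,\ 2^{2i}X,\ 2^{(K-1)i}Y\big)(\omega,2^iu).
\]
For large $i$ all three are comparable to $1$ in modulus. By Lemma \ref{lem:pole}(i), $2^{-(K-3)i}J$ is then the sum of $\pi|X_i|/(2|Y_i|)$ and a function of $(X_i,Y_i)$ that is uniformly bounded in $C^1$. For bounded $i$, Lemma \ref{lem:geom} shows that $J$ is evaluated on a compact set where it is smooth. So, up to the cutoffs, $a_i$ and $b_i$ are uniformly Lipschitz functions of $(R_i,X_i,Y_i)$.

By \eqref{eq:Radon}, these three quantities are $O(1)$ in $H^{31/20}\subset C^{1/20}$ and $O(2^i)$ in $H^{21/10}\subset C^{1/3}$. Hence
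\[
\norm{a_i}_{C^{1/20}}+\norm{a_i}_{H^1}+\norm{b_i}_{H^1}+2^{-i}\norm{b_i}_{C^{1/3}}\lesssim1 .
\]
The corresponding parts of $A_j$ and $B_j$ are
\begin{equation}\label{eq:sum}
\sum_{i\le j+3}\cT_{2^{j-i}}(\omega\otimes\omega\,a_i),\qquad\sum_{i\le j+3}2^{j-i}\,\cT_{2^{j-i}}(\omega b_i).
\end{equation}
They obey the upper bounds in \eqref{eq:H} by Lemma \ref{lem:back}.

\smallskip\noindent\textbf{Step 2: near the threshold.} The remaining parts are $\cT_{2^j}(\omega\otimes\omega\,\eta a)$ and $2^j\cT_{2^j}(\omega\eta b)$. By symmetry we consider only $\cU$. Viewed as a function of $\Psi$, the truncated kernel satisfies
\begin{equation}\label{eq:Jt}
\tilde J\lesssim\log(2+|Y|^{-1}),\qquad|\nabla\tilde J|\lesssim|Y|^{-1},
\end{equation}
by Lemma \ref{lem:pole}(ii). Thus $b$ is continuous across $u=u_F(z)$, and $|\nabla b|\lesssim\log(2+|u-u_F(z)|^{-1})$. So $\eta b$ is bounded in $W^{1,p}$ for each finite $p$, and in particular in $H^1\cap C^{1/3}$. Lemma \ref{lem:back} completes the bounds on $B_j$.

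Let $0<\theta<\theta'<1/2$. Then \eqref{eq:Jt} implies
\[
|\tilde J(\Psi)-\tilde J(\Psi')|\lesssim|\Psi-\Psi'|^\theta\big(|Y|^{-\theta'}+|Y'|^{-\theta'}\big).
\]
Indeed, if $|\Psi-\Psi'|\le|Y|/2$ we use the gradient bound. Otherwise $|Y|+|Y'|\lesssim|\Psi-\Psi'|$ and we use the logarithmic bound. As $\Psi$ and $R$ are Lipschitz on $\cU$, the function $g=\omega\otimes\omega\,\eta a$ satisfies the first inequality of \eqref{eq:maj} with
\[
\mu=C|u-u_F(z)|^{-\theta'}\mathbf 1_\cU .
\]
Since $\mu\in L^2$ and $\theta<1/2$ is arbitrary, $g$ is bounded in $H^m$ for each $m<1/2$. This gives the Sobolev bound on $A_j$.

\smallskip\noindent\textbf{Step 3: the majorant.} For the H\"older bound on $A_j$, it remains to show that $\cR^*\mu\lesssim\brak v^{-1}$. Extend $u_F$ to a Lipschitz function on $[-1,1]$, and put $h=\omega\cdot v-u_F(\omega_3)$.

If $|v|$ is large, use $u=\omega\cdot v$ and the azimuth $\phi$ about $v$ as coordinates on $\Sp$. Then $d\omega=|v|^{-1}du\,d\phi$, and $\partial_uh=1+O(|v|^{-1})$ for $|u|\le1$. The claim follows.

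If $v$ is bounded, use $z\in I$ and the azimuth about the $v_3$ axis. With $v_\perp=(v_1,v_2)$,
\[
h=zv_3+\sqrt{1-z^2}\,|v_\perp|\cos\phi-u_F(z),\qquad\partial_z\Big(\frac hz\Big)=\frac{u_F-zu_F'}{z^2}+O(|v_\perp|).
\]
For $|v_\perp|$ below a small constant, Lemma \ref{lem:geom}(iii) gives $\partial_z(h/z)\gtrsim1$, so $\int_I|h|^{-\theta'}dz\lesssim1$. Otherwise $\int_0^{2\pi}|h|^{-\theta'}d\phi\lesssim1$, because $\theta'<1/2$.
\end{proof}

\section{Parabolic estimates}

In this section $A(t,v)$ and $B(t,v)$ are measurable and satisfy \eqref{eq:H} uniformly in $t\in[0,T]$. We study the linear problem
\begin{equation}\label{eq:lin}
\partial_tG=\nabla\cdot(A\nabla G-BG),\qquad G(0)=F_{in},\qquad\norm{F_{in}}_\cX\le\norm{F_*}_\cX+1 .
\end{equation}
For a scalar function $f$ on $\R^3$ we now write $f_j=2^{Kj}\chi_jf(2^j\cdot)$ and $\tilde f_j=2^{Kj}\tilde\chi_jf(2^j\cdot)$.

\subsection{Estimates on frequency blocks}

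\begin{lemma}\label{lem:LP}
Let $p\ge2$ be an even integer and $\lambda\ge1$. Suppose that $f\in L^\infty_\tau W^{1,p}$ solves
\[
\partial_\tau f=\nabla\cdot(\bar A\nabla f)+H\qquad\text{on }[0,\tau_0]\times\R^3,\quad\tau_0\le\lambda^{-2},
\]
where $\bar A$ is bounded and $\bar A\gtrsim\Id$. Put $g_q=[\Delta_q,\bar A]\nabla f$. Then
\begin{equation}\label{eq:LP}
\norm{\Delta_qf(\tau)}_{L^p}\lesssim e^{-c4^q\tau}\norm{\Delta_qf(0)}_{L^p}+\frac{\norm{g_q}_{L^\infty_\tau L^p}}{\lambda+2^q}+\frac{\norm{\Delta_qH}_{L^\infty_\tau L^p}}{(\lambda+2^q)^2},
\end{equation}
with constants independent of the upper bound on $\bar A$. Moreover, for $s>0$,
\begin{align}
\norm{g_q}_{L^p}&\lesssim2^{-q/20}\norm{\bar A}_{C^{1/20}}\norm{\nabla f}_{L^p},\label{eq:comp}\\
2^{qs}\norm{g_q}_{L^2}&\lesssim\norm{\bar A}_{C^{1/20}}\norm{\nabla f}_{\cB^{s-1/20}_2}+\norm{\bar A-\Id}_{H^s}\norm{\nabla f}_{L^\infty}.\label{eq:com2}
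\end{align}
\end{lemma}

\begin{proof}
The block $\varphi=\Delta_qf$ solves $\partial_\tau\varphi=\nabla\cdot(\bar A\nabla\varphi+g_q)+\Delta_qH$. Multiply by $\varphi^{p-1}$ and integrate by parts. For $q\ge1$ we use Danchin's form of the Bernstein inequality \cite[Lemma 2.8]{BCD}: if $\widehat\varphi$ is supported in an annulus $|\xi|\approx2^q$, then $\int|\nabla\varphi|^2\varphi^{p-2}\gtrsim4^q\int\varphi^p$. With $y=\norm\varphi_{L^p}$, the inequalities of Young and H\"older give
\[
\frac d{d\tau}y^2+c4^qy^2\lesssim\lambda^2y^2+\norm{g_q}_{L^p}^2+(\lambda+2^q)^{-2}\norm{\Delta_qH}_{L^p}^2 .
\]
This also holds for $q=0$, since $\lambda\ge1$. Gronwall's lemma gives \eqref{eq:LP}.

The bound \eqref{eq:comp} follows by writing the commutator with the kernel of $\Delta_q$. For \eqref{eq:com2}, split $\bar A=A'+A''$, where $A'=\Id+\sum_{q'\le q-4}\Delta_{q'}(\bar A-\Id)$. Only frequencies of $\nabla f$ of size about $2^q$ enter $[\Delta_q,A']\nabla f$, so the proof of \eqref{eq:comp} yields the first term. The commutator with $A''$ is bounded by $C\norm{A''}_{L^2}\norm{\nabla f}_{L^\infty}$, which yields the second.
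\end{proof}

\subsection{Weighted estimates for short times}

\begin{proposition}\label{prop:lin}
There is $T_0>0$, depending only on $K$, $F_*$ and the constants in \eqref{eq:H}, such that for $T\le T_0$ problem \eqref{eq:lin} has a unique solution $G\in L^\infty(0,T;H^1)$. For $t\le T$, $j\ge0$ and $0\le\theta\le1$, the difference $f=G-F_{in}$ satisfies
\begin{gather}
\norm{f_j}_{L^\infty}\lesssim T^{1/2},\qquad\norm{\nabla f_j}_{L^\infty}\lesssim2^{3j/5},\qquad\norm{\partial_tf_j}_{H^{-1}}\lesssim1,\label{eq:lin1}\\
\norm{f_j}_{\cB^{12/5-\theta}_2}\lesssim T^{\theta/2}\,2^{(6/5-3\theta/2)j}.\label{eq:lin2}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{eq:H}, $A$ is bounded and $|B|^2\Id\lesssim A$. The $L^2$ energy estimate therefore gives uniqueness.

Mollifying $A$ and $B$ preserves \eqref{eq:H}, and truncating and mollifying $F_{in}$ preserves its bound in $\cX$, both up to constants. After these operations the data are in $C_c^\infty$, and all derivatives of the coefficients are $O(\brak v^{-1/2})$. Vanishing viscosity and polynomially weighted energy estimates then give a Schwartz solution. It is enough to prove the stated bounds for such solutions and to take a weak limit. In particular, all the suprema over $j$ below are finite.

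\smallskip\noindent\textbf{Step 1: localization.} Put
\[
\tau=2^{-3j}t,\qquad\lambda=T^{-1/2}2^{3j/2},\qquad\bar A_j=A_j+(1-\tilde\chi_j)\Id .
\]
Then $\tau\le\lambda^{-2}$ and $\bar A_j\gtrsim\Id$. With $S_j=A_j\nabla\tilde F_{in,j}-B_j\tilde F_{in,j}$, we have $\partial_\tau f_j=\nabla\cdot(\bar A_j\nabla f_j)+H_j$, where
\begin{equation}\label{eq:Hj}
H_j=\nabla\cdot\big(\chi_j(S_j-B_j\tilde f_j)-\tilde f_jA_j\nabla\chi_j\big)-\nabla\chi_j\cdot(S_j-B_j\tilde f_j)-\nabla\chi_j\cdot A_j\nabla\tilde f_j .
\end{equation}
In the rest of the proof every norm includes a supremum in time. For $s>0$, define
\[
\tn{f_j}=\norm{f_j}_{\cB^{s+1}_p}+\lambda\norm{f_j}_{\cB^s_p}.
\]
Then $\tn{\tilde f_j}\lesssim\max_{|i-j|\le3}\tn{f_i}$, and
\begin{equation}\label{eq:interp}
\norm{f_j}_{\cB^{s+1-\theta}_p}\le\lambda^{-\theta}\tn{f_j}\qquad(0\le\theta\le1).
\end{equation}
Since $f_j(0)=0$, the bound \eqref{eq:LP} gives
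\begin{equation}\label{eq:master}
\tn{f_j}\lesssim\sup_q2^{qs}\norm{g_q}_{L^p}+\sup_q\frac{2^{qs}}{\lambda+2^q}\norm{\Delta_qH_j}_{L^p}.
\end{equation}
A term $P$ or $\nabla\cdot P$ in $H_j$ contributes at most $C\lambda^{-\theta}\norm P_{\cB^{s+\theta}_p}$ to \eqref{eq:master}, for any $\theta\in[0,1]$. The last term of \eqref{eq:Hj} contributes at most $C\lambda^{-1}\norm{A_j\nabla\tilde f_j}_{\cB^s_p}$.

\smallskip\noindent\textbf{Step 2: the Lipschitz bound.} Take $s=1/40$ and $p=200$. By \eqref{eq:comp} and \eqref{eq:interp}, the commutator contributes $O((1+j)\lambda^{-1/80})\tn{f_j}$. By \eqref{eq:prod} and \eqref{eq:H}, the terms containing $\tilde f_j$ contribute $O((1+j)2^j\lambda^{-1})\tn{\tilde f_j}$. Both prefactors tend to $0$ with $T$, uniformly in $j$.

The source $A_j\nabla\tilde F_{in,j}$ contributes $O(1+j)$. For $B_j\tilde F_{in,j}$ we take $\theta=1/3-1/40$ and obtain
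\[
\lambda^{-\theta}(1+j)2^j\le(1+j)2^{43j/80}\lesssim2^{3j/5}.
\]
Multiply \eqref{eq:master} by $2^{-3j/5}$, take the supremum over $j$, and absorb the small terms. This gives $\tn{f_j}\lesssim2^{3j/5}$. Since $s>3/p$, we deduce that
\[
\norm{\nabla f_j}_{L^\infty}+\lambda\norm{f_j}_{L^\infty}\lesssim2^{3j/5}.
\]
These are the first two bounds in \eqref{eq:lin1}. The third follows from the equation, because $\partial_t=2^{-3j}\partial_\tau$.

\smallskip\noindent\textbf{Step 3: the Besov bound.} Take $s=7/5$ and $p=2$, and use \eqref{eq:H} with $m=2/5$. By \eqref{eq:com2}, \eqref{eq:interp} and Step 2, the commutator contributes at most
\[
C(1+j)\lambda^{-1/20}\tn{f_j}+C2^{j/2}2^{3j/5}.
\]
By \eqref{eq:prod} and Step 2, the terms containing $\tilde f_j$ contribute at most $C(1+j)2^j\lambda^{-1}\tn{\tilde f_j}+C2^{6j/5}$. Also $\norm{S_j}_{\cB^{7/5}_2}\lesssim2^{6j/5}$. Absorbing as before, we get $\tn{f_j}\lesssim2^{6j/5}$. Now \eqref{eq:lin2} follows from \eqref{eq:interp}.
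\end{proof}

\subsection{Dissipation of fine scales}

The coefficients have slightly more regularity than we have used so far. This lets us show that the dispersion function quickly forgets a sufficiently fine component of the data.

\begin{proposition}\label{prop:forget}
In Proposition \ref{prop:lin}, suppose that $F_{in}=F_1+w$, where $\norm{F_1}_{H^{49/20}_K}\le C_1$. Suppose also that $F_1$ and $G(t)$ are axisymmetric. Then, for $0<t\le T$,
\begin{equation}\label{eq:forget}
\sup_\cU|\Psi_{G(t)}-\Psi_{F_1}|\lesssim_{C_1}t^{29/40}+t^{-1/2}\norm w_{H^0_K}.
\end{equation}
\end{proposition}

\begin{proof}
The function $G_j$ solves $\partial_\tau G_j=\nabla\cdot(\bar A_j\nabla G_j)+H_j$, where $H_j$ is given by \eqref{eq:Hj} with $S_j=0$ and $G$ in place of $f$. By Proposition \ref{prop:lin}, $G_j$ and $\tilde G_j$ are $O(2^{6j/5})$ in $\cB^{12/5}_2\cap W^{1,\infty}$. Use \eqref{eq:H} with $m=9/20$, the product rule \eqref{eq:prod}, and \eqref{eq:com2} with $s=29/20$. Since $29/20-1/20=7/5$, we obtain
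\[
\norm{H_j}_{\cB^{9/20}_2}+\sup_q2^{29q/20}\norm{g_q}_{L^2}\lesssim2^{3j}.
\]
Let $W=\norm w_{H^0_K}$. Then \eqref{eq:LP} with $\lambda=1$ gives
\begin{equation}\label{eq:hi}
\norm{\Delta_qG_j(\tau)}_{L^2}\lesssim e^{-c4^q\tau}W+2^{3j}2^{-49q/20}.
\end{equation}
Inserting $\Delta_q(\bar A_j\nabla G_j)=\bar A_j\nabla\Delta_qG_j+g_q$ into the equation, we also get
\begin{equation}\label{eq:lo}
\norm{\partial_\tau\Delta_qG_j}_{L^2}\lesssim(1+j)\,4^q\big(W+2^{3j}2^{-49q/20}\big).
\end{equation}

We now estimate $\Delta_q(G_j(\tau)-F_{1,j})$. When $4^q\tau\ge1$, we use \eqref{eq:hi} and the bound on $F_1$. When $4^q\tau<1$, we integrate \eqref{eq:lo} from the initial value $\Delta_qw_j$. Multiplying by $2^q$ and summing over $q$ gives
\[
\norm{G_j(\tau)-F_{1,j}}_{\cB^1_{2,1}}\lesssim(1+j)\big(\tau^{-1/2}W+2^{3j}\tau^{29/40}\big)\lesssim2^{4j}\big(t^{-1/2}W+t^{29/40}\big).
\]
Finally apply \eqref{eq:Radonsup}. The series $\sum_j2^{(1-K)j}2^{4j}$ converges, since $K\ge6$.
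\end{proof}

\section{Construction and breakdown of the distribution function}

\subsection{Perturbations with a prescribed dispersion function}

Fix $0\le\sigma\in C_c^\infty((1,2))$ with $\int\sigma=1$, and let $\Theta(x)=\int e^{ixt}\sigma(t)\,dt$. This is a Schwartz function satisfying
\begin{equation}\label{eq:Theta}
\Theta(0)=1,\qquad|\Theta(x)|<1\ \text{ for }x\ne0,\qquad\Theta'(0)=i\sigma_1\ \text{ with }\sigma_1>0 .
\end{equation}
Let $\zeta\in C_c^\infty((0,1);\C)$, let $U\in C^\infty([0,1];\R)$, and let $0<\rho\le1$. Define a real axisymmetric Schwartz function $V=V[\zeta,U,\rho]$ by
\[
\widehat V(t\omega)=\frac\rho t\,\sigma(\rho t)\,\zeta(z)\,e^{-itU(z)}\quad(t>0,\ z\ge0),\qquad\widehat V(-\xi)=\overline{\widehat V(\xi)} .
\]
Its Fourier transform vanishes near the origin, and by \eqref{eq:Psi}
\begin{equation}\label{eq:PsiV}
\Psi_V(z,u)=\zeta(z)\,\Theta\Big(\frac{u-U(z)}\rho\Big)\qquad(z\ge0).
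\end{equation}
Fix also $\zeta_0\in C_c^\infty((-1,1))$ with $0\le\zeta_0\le1$, equal to $1$ at the origin and nowhere else.

\begin{lemma}\label{lem:packet}
Let $\zeta(z)=c\,\zeta_0((z-z_0)/\ell)$ be supported in $(0,1)$, and let $\rho\le\ell\le1$. For all $L,s\ge0$,
\[
\norm{\brak v^LV}_{H^s}\lesssim\ell^{1/2}\rho^{1/2-s},\qquad\norm{\brak v^LV}_{C^s}\lesssim\ell\,\rho^{-1-s},
\]
with constants independent of $\rho$, $\ell$ and $z_0$. In particular the same bounds hold in $H^s_K$ and $C^s_K$.
\end{lemma}

\begin{proof}
The function $\widehat V$ is supported in a subset of $\{|\xi|\approx\rho^{-1}\}$ of measure $O(\ell\rho^{-3})$. Derivatives in $\xi$ of the phase $|\xi|U(\xi_3/|\xi|)$ are bounded there, and each derivative of $\zeta(\xi_3/|\xi|)$ costs at most $C\rho/\ell\le C$. So all derivatives of $\widehat V$ are $O(\rho^2)$. The bounds follow from Plancherel's theorem and Fourier inversion.
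\end{proof}

\subsection{Construction of a threshold state}\label{sec:thr}

\begin{proposition}\label{prop:thr}
There exists a threshold state.
\end{proposition}

\begin{proof}
By \eqref{eq:flat}, we can fix $u_0\in(0,1/2)$ such that $\psi=\Psi_{F^\flat}(u_0)$ has positive real part. For $0<2\ell<z_0<1/2$ and $0\le\beta\le2$, put
\[
V_\ell=V\big[-\psi\,\zeta_0((\cdot-z_0)/\ell),\,u_0,\,\ell\big],\qquad F_{\beta,\ell}=F^\flat+\beta V_\ell .
\]
In the variables $y=(z-z_0)/\ell$ and $x=(u-u_0)/\ell$, the dispersion function for $z\ge0$ is
\[
\Psi_{\beta,\ell}=\Psi_{F^\flat}(u_0+\ell x)-\beta\psi\,\zeta_0(y)\Theta(x).
\]

\smallskip\noindent\textbf{Step 1: positivity.} By Lemma \ref{lem:packet}, $|V_\ell|\lesssim\brak v^{-K-1}$ uniformly in $\ell$ and $z_0$. So there is $r_0$ such that $|V_\ell|\le F^\flat/4$ for $|v|\ge r_0$. Now fix $z_0<u_0/r_0$. Fourier inversion gives
\[
|V_\ell(v)|\lesssim\int_{-1}^1\int_0^{2\pi}\Big|\Theta'\Big(\frac{zv_3+\sqrt{1-z^2}\,|v_\perp|\cos\phi-u_0}\ell\Big)\Big|\,d\phi\,dy,\qquad z=z_0+\ell y .
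\]
Let $\ell\to0$ and $v_\ell\to v$, with $|v|\le r_0$. Since $z_0v_3\ne u_0$, the numerator has a nonzero limit for almost every $\phi$. By dominated convergence, $V_\ell(v_\ell)\to0$. Hence $V_\ell\to0$ uniformly on $|v|\le r_0$, and $F_{\beta,\ell}\ge F^\flat/2$ for small $\ell$.

\smallskip\noindent\textbf{Step 2: the limit profile.} Call $(y,x)$ a \emph{contact point} if $\Psi_{\beta,\ell}(y,x)\in(-\infty,0]$. By \eqref{eq:flat}, the distance from $\Psi_{F^\flat}(u)$ to $(-\infty,0]$ is at least $c\brak u^{1-K}\gtrsim\brak x^{1-K}$. As $\Theta$ decays rapidly, all contact points lie in a compact set independent of $\beta$ and $\ell$. On compact sets, and uniformly in $\beta$,
\[
\Psi_{\beta,\ell}\longrightarrow\Psi_{\beta,0}:=\psi\big(1-\beta\zeta_0(y)\Theta(x)\big)\quad\text{in }C^1\text{ as }\ell\to0 .
\]
Since $\operatorname{Re}\psi>0$, the closed disc with center $\psi$ and radius $|\psi|$ meets $(-\infty,0]$ only at $0$. By \eqref{eq:Theta}, for $\beta\le1$ the limit profile has a contact point only when $\beta=1$, and that point is $(0,0)$. There we have
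\begin{equation}\label{eq:contact}
\partial_x\Psi=-i\sigma_1\psi,\qquad\partial_y\Psi=0,\qquad\partial_\beta\Psi=-\psi .
\end{equation}
In particular $\partial_xY=-\sigma_1\operatorname{Re}\psi<0$. Along the curve $\{y=0,\ Y=0\}$, \eqref{eq:contact} gives $dX/d\beta=-|\psi|^2/\operatorname{Re}\psi<0$. So for $\beta$ slightly larger than $1$, the curve $x\mapsto\Psi_{\beta,0}(0,x)$ crosses $(-\infty,0)$ transversally. This crossing persists for small $\ell$.

\smallskip\noindent\textbf{Step 3: first contact.} Let $\beta_\ell$ be the least $\beta$ for which $\Psi_{\beta,\ell}$ has a contact point. By Step 2 and compactness, $\beta_\ell$ exists for small $\ell$. Moreover $\beta_\ell\to1$, and the contact points of $\Psi_{\beta_\ell,\ell}$ tend to $(0,0)$.

By \eqref{eq:contact}, we can choose a small rectangle $\{|y|\le y_1,\ |x|\le x_1\}$ on which the imaginary part $Y$ of $\Psi_{1,0}$ satisfies
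\[
\partial_xY<0,\qquad Y(y,-x_1)>0>Y(y,x_1),\qquad|\partial_yY|<\tfrac12u_0|\partial_xY| .
\]
For small $\ell$, these inequalities also hold for $\Psi_{\beta_\ell,\ell}$, and all its contact points are interior to the rectangle. Fix such an $\ell$, put $F_*=F_{\beta_\ell,\ell}$, and let $\cU$ be the rectangle in the variables $(z,u)$.

Condition (b) holds by construction. Condition (c) holds because $|u_*'|<u_0/2$ and $u_*=u_0+O(\ell)$. If $X<0$ at some contact point, the implicit function theorem would give a contact point for a smaller $\beta$. So every contact point is a zero, which is (a).
\end{proof}

\subsection{The truncated equation}

From now on $F_*$ is any threshold state, and $\delta$ is given by Lemma \ref{lem:geom}. We consider axisymmetric data with
\begin{equation}\label{eq:data}
\norm{F_{in}-F_*}_\cX\le1,\qquad\norm{F_{in}-F_*}_\cY\le\delta/4 .
\end{equation}
Taking $\theta=5/6$ and $\theta=1/5$ in \eqref{eq:lin2} gives
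\begin{equation}\label{eq:gain}
2^{j/20}\norm{f_j}_{\cB^{47/30}_2}+2^{-9j/10}\norm{f_j}_{\cB^{11/5}_2}\lesssim T^{1/10}.
\end{equation}
This is strictly stronger than a bound in $\cY$, both in regularity and in decay. We fix $T\le T_0$, depending only on $\kappa$, $K$ and $F_*$, so small that the solution of \eqref{eq:lin} on any interval $[0,T']\subset[0,T]$ satisfies
\begin{equation}\label{eq:half}
\norm{G(t)-F_*}_\cY\le\delta/2 .
\end{equation}

\begin{proposition}\label{prop:exist}
Under \eqref{eq:data}, there is an axisymmetric $F\in C([0,T];\cY)$ with
\begin{equation}\label{eq:trunc}
\partial_tF=\nabla\cdot(\tilde A_F\nabla F-\tilde B_FF),\qquad F(0)=F_{in},\qquad\norm{F(t)-F_*}_\cY\le\delta/2 .
\end{equation}
Suppose in addition that $F_{in}$ is smooth and that $\fm(F(t))>0$ for $t<T_*$, where $T_*\le T$. Then $F$ is a solution of \eqref{eq:LB} on $[0,T_*]$, classical for $t<T_*$. Any other solution with the same data agrees with $F$ on the part of $[0,T_*]$ where it is defined.
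\end{proposition}

\begin{proof}
\textbf{Step 1: existence.} Consider the closed convex set of axisymmetric $F\in C([0,T];\cY)$ with $\norm{F(t)-F_*}_\cY\le\delta$. Map such an $F$ to the solution $G$ of \eqref{eq:lin} with $(A,B)=(\tilde A_F,\tilde B_F)$. These coefficients satisfy \eqref{eq:H} by Proposition \ref{prop:coef}, and $G$ is axisymmetric by uniqueness.

By \eqref{eq:gain}, $G(t)-F_{in}$ stays in a fixed compact subset of $\cY$. Interpolating \eqref{eq:gain} with the last bound in \eqref{eq:lin1} shows that $G$ is uniformly H\"older continuous in time with values in $\cY$. With \eqref{eq:half}, we see that the map sends the set into a relatively compact subset of itself.

Suppose that $F_n\to F$. Then $\tilde J_{F_n}\to\tilde J_F$ almost everywhere, and the sequence is bounded in $L^2_{loc}$ by \eqref{eq:Jt}. So the coefficients converge in $L^1_{loc}$. Every limit point of $G_n$ therefore solves the limit problem and equals $G$. The map is thus continuous, and Schauder's fixed point theorem gives \eqref{eq:trunc}.

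\smallskip\noindent\textbf{Step 2: regularity.} By Lemma \ref{lem:margin}, $F$ solves \eqref{eq:AB} on $[0,T_*]$. On compact subintervals of $[0,T_*)$, and for bounded $u$, the values of $\Psi_F$ stay in a compact set where $J$ is smooth. By \eqref{eq:Radon}, $J(\Psi_F)R_F$ and $J(\Psi_F)\partial_uR_F$ are then H\"older continuous in time with values in the algebra $H^2_{loc}$.

The operator $\cR^*$ gains one derivative locally. So $A_F$ and $B_F$ are H\"older continuous in time with values in $H^3_{loc}\subset C^{3/2}_{loc}$. Interior parabolic Schauder theory shows that $F$ is classical.

\smallskip\noindent\textbf{Step 3: uniqueness.} Let $F'$ be another solution, not necessarily axisymmetric, with $F'(t_0)=F(t_0)$ for some $t_0<T_*$. By continuity, it suffices to show that they agree for a short time after $t_0$.

On such an interval, both are as close as we wish to the stable state $F(t_0)$ in $\cY$. So Step 1 of the proof of Proposition \ref{prop:coef} applies to both with $\eta=0$, with constants depending on $t_0$. That step uses no symmetry. In particular
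\[
\brak v^{-1}\Id\lesssim A_{F'}\lesssim\Id,\qquad|B_{F'}|\lesssim\brak v^{-1/2}.
\]
Put $d=F'-F$ and $E=\norm{\brak v^{K-2}d}_{L^2}$. Note that $\brak v^{K-2}d\in H^1$ and $\norm d_{H^0_{K-1/2}}\lesssim E$. The difference solves
\[
\partial_td=\nabla\cdot(A_{F'}\nabla d-B_{F'}d+\Phi),\qquad\Phi=(A_{F'}-A_F)\nabla F-(B_{F'}-B_F)F .
\]
The weighted energy estimate gives $\frac d{dt}E^2\lesssim E^2+\norm{\brak v^{K-3/2}\Phi}_{L^2}^2$.

By \eqref{eq:Radon}, the normalized quantities $(R_i,X_i,Y_i)$ of the two solutions differ by $O(2^{i/2}E)$ in $L^2$. The same is true of $a_i$ and $b_i$, which are Lipschitz functions of them. By \eqref{eq:sum} and \eqref{eq:back},
\[
\norm{(A_{F'}-A_F)_j}_{L^2}\lesssim2^{j/2}E,\qquad\norm{(B_{F'}-B_F)_j}_{L^2}\lesssim2^jE .
\]
Using \eqref{eq:lin1} for $F$, we get $\norm{\chi_j\Phi(2^j\cdot)}_{L^2}\lesssim2^{-(K+2)j}2^{11j/10}E$. The $L^2$ norm of $\brak v^{K-3/2}\Phi$ on the $j$-th shell is therefore $O(2^{-9j/10}E)$. Hence $\frac d{dt}E^2\lesssim E^2$, and $d=0$.
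\end{proof}

\subsection{Crossing the threshold}

We add to $F_*$ a destabilizing perturbation of width $\ell$, and a finer one that exactly cancels it on the curve $u=u_*(z)$. Collisions remove the finer perturbation first.

\begin{proof}[\textbf{Proof of Theorems \ref{thm:main} and \ref{thm:thr}}]
Threshold states exist by Proposition \ref{prop:thr}. Let $F_*$ be any of them, and choose an interior point $z_*$ of $I$ with $\Psi_{F_*}(z_*,u_*(z_*))=0$. Extend $u_*$ smoothly to $[0,1]$, and fix $\zeta_1\in C_c^\infty((0,1))$ equal to $1$ on $I$.

\smallskip\noindent\textbf{Step 1: the data.} For large $M$ and small $\ell$, put $\alpha=\ell^{29/20}$ and $\zeta_\ell=\zeta_0((\cdot-z_*)/\ell)$. Define
\[
F_1=F_*+\frac\alpha2V[\zeta_1,u_*,1]-\alpha V[\zeta_\ell,u_*,\ell],\qquad w=\alpha V[\zeta_\ell,u_*,\ell/M],\qquad F_{in}=F_1+w .
\]
Lemma \ref{lem:packet} gives, with constants independent of $\ell$ and $M$,
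\begin{equation}\label{eq:sizes}
\norm{F_1}_{H^{49/20}_K}\lesssim1,\qquad\norm w_{H^0_K}\lesssim\alpha\ell M^{-1/2},\qquad\norm{F_1-F_*}_\cX+\norm w_\cX\lesssim M^3\ell^{1/20}.
\end{equation}
If $\ell$ is small in terms of $M$, both $F_1$ and $F_{in}$ therefore satisfy \eqref{eq:data}. In particular $F_{in}$ is positive. It has mass one, because the Fourier transform of $F_{in}-F^\flat$ vanishes at the origin.

By \eqref{eq:PsiV}, the dispersion functions of the three perturbations are real on the curve $u=u_*(z)$. So $u_{F_1}=u_{F_{in}}=u_*$, and on this curve
\[
X_{F_{in}}=X_{F_*}+\frac\alpha2,\qquad X_{F_1}=X_{F_*}+\frac\alpha2-\alpha\zeta_\ell .
\]
On the curve, $X_{F_*}$ is nonnegative and vanishes at $z_*$. Hence
\begin{equation}\label{eq:margins}
\fm(F_{in})=\frac\alpha2,\qquad\fm(F_1)=-\frac\alpha2 .
\end{equation}
By Lemma \ref{lem:margin}, $F_{in}$ is stable.

\smallskip\noindent\textbf{Step 2: the margin changes sign.} Put $T_1=\ell^2M^{-1/2}$, which is less than $T$ for small $\ell$. Let $F\in C([0,T_1];\cY)$ be \emph{any} axisymmetric solution of \eqref{eq:trunc}. By Proposition \ref{prop:coef}, it solves \eqref{eq:lin} with coefficients satisfying \eqref{eq:H}. Then \eqref{eq:mLip}, \eqref{eq:forget} and \eqref{eq:sizes} give
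\[
|\fm(F(T_1))-\fm(F_1)|\lesssim T_1^{29/40}+T_1^{-1/2}\alpha\ell M^{-1/2}=\alpha\big(M^{-29/80}+M^{-1/4}\big).
\]
The implicit constant is independent of $M$ and $\ell$, provided that \eqref{eq:data} holds. We first fix $M$ so large that the resulting bound is at most $\alpha/4$, and then take $\ell$ small. By \eqref{eq:margins},
\begin{equation}\label{eq:neg}
\fm(F(T_1))\le-\alpha/4<0 .
\end{equation}

\smallskip\noindent\textbf{Step 3: loss of stability.} Let $F$ be the solution given by Proposition \ref{prop:exist}. The function $t\mapsto\fm(F(t))$ is continuous, positive at $0$ and negative at $T_1$. Let $T_*\in(0,T_1)$ be its first zero. The first statement of Theorem \ref{thm:main} follows from Proposition \ref{prop:exist} and Lemma \ref{lem:margin}.

Since $\fm(F(T_*))=0$, the function $\Psi_{F(T_*)}$ vanishes at some point $P\in\cU$. Then $\Psi_{F(t)}(P)\to0$ as $t\uparrow T_*$, and Fatou's lemma gives $J(\Psi_{F(t)}(P))\to\infty$. This is the second statement.

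\smallskip\noindent\textbf{Step 4: no continuation.} Suppose that $F'$ is an axisymmetric solution on $[0,T_1]$ with data $F_{in}$. Let $[0,T']$ be the largest subinterval on which $\norm{F'(t)-F_*}_\cY\le\delta$.

Since $A_{F'}$ is locally integrable, Lemma \ref{lem:margin} gives $\fm(F'(t))\ge0$ for almost every $t\le T'$. By continuity this holds for every $t\le T'$. So the truncation is inactive, and on $[0,T']$ the function $F'$ solves \eqref{eq:lin} with coefficients satisfying \eqref{eq:H}. By \eqref{eq:half}, $\norm{F'(t)-F_*}_\cY\le\delta/2$ there, which forces $T'=T_1$.

Thus $F'$ solves \eqref{eq:trunc} on $[0,T_1]$ and $\fm(F'(T_1))\ge0$. This contradicts \eqref{eq:neg} and proves the third statement.

Finally, with $M$ fixed, $\norm{F_{in}-F_*}_\cX+T_1\to0$ as $\ell\to0$. This proves Theorem \ref{thm:thr}.
\end{proof}

\phantomsection
\end{document}
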